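\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,cite}
\usepackage[margin=1in]{geometry}

\def\calL{\mathcal{L}}
\def\calA{\mathcal{A}}
\def\calS{\mathcal{S}}
\def\st{$s$-$t$}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\len}[1]{|\overline{#1}|}
\newtheorem{observation}{Observation}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent{\textbf{Proof:}}\rm}{\hfill $\Box$\rm\bigskip}

\title{Shortest Paths in Line Arrangements in Optimal Time and Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-0.5in}
\begin{abstract}
Given $n$ lines in the plane and two points $s$ and $t$ on them, we consider finding a Euclidean shortest path from $s$ to $t$ that stays on the lines. Equivalently, the obstacles are the open faces of the arrangement. The best known algorithm builds the arrangement and takes $O(n^2)$ time, and it has been open for about thirty years whether subquadratic time is possible. We give a deterministic exact algorithm of $O(n\log n)$ time and $O(n)$ space, and we prove a matching $\Omega(n\log n)$ lower bound in the algebraic computation tree model. The algorithm rests on a structural fact: although the arrangement can have $\Theta(n^2)$ vertices, a shortest path needs to turn only at $O(n)$ candidates, which are read off one convex polygon and one convex hull in three dimensions. More precisely, the running time is $O(n\log h)$, where $h=O(n)$ is the total size of three convex polygons determined by the input.
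\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\calL$ be a set of $n$ lines in the plane, and let $\calA$ be their union. Given two points $s,t\in\calA$, we want a Euclidean shortest \st\ path in $\calA$. This is a shortest path problem among convex obstacles, namely the open faces of the arrangement of $\calL$.

When the obstacles are listed explicitly, the complexity of shortest paths in the plane is well understood. For disjoint polygonal obstacles with $N$ vertices, Hershberger and Suri~\cite{HS} achieved the optimal time $O(N\log N)$. Wang~\cite{Wang21} reduced the space of their algorithm to the optimal $O(N)$, and later refined the time bound for domains with few obstacles~\cite{Wang23}. In an arrangement, however, $n$ lines describe obstacles with $N=\Theta(n^2)$ vertices. Any method that visits all obstacles, including the continuous Dijkstra method of these papers, takes quadratic time. The question is whether an exact shortest path can be found while ignoring almost all of them.

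The problem can be solved in $O(n^2)$ time and space by constructing the arrangement~\cite{EOS} and running the linear-time shortest path algorithm for planar graphs~\cite{HKRS}. The question of finding a subquadratic algorithm is attributed to van Kreveld and dates from the mid-1990s; see~\cite{BEKMS,EH99} and Mitchell's survey~\cite{Mitchell}. Progress has been limited to approximations and special cases. Bose, Evans, Kirkpatrick, McAllister, and Snoeyink~\cite{BEKMS} gave a $2$-approximation in $O(n\log n)$ time. Eppstein and Hart~\cite{EH99} solved the problem exactly in $O(n+k^2)$ time when the lines have $k$ distinct orientations. Kavitha and Varadarajan~\cite{KV} and Hart~\cite{Hart} obtained linear time for grid-like arrangements formed by two pencils of lines. Likhtarov~\cite{Likhtarov} showed that certain lines are never used by a shortest path and gave a further approximation algorithm. To our knowledge, $O(n^2)$ has remained the best time bound for the general problem.

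\subsection{Our result}

We solve the general problem in $O(n\log n)$ time and $O(n)$ space, and we show that this time is optimal. The algorithm is deterministic and needs no general position assumption. As is usual for Euclidean shortest paths, it runs on a real RAM with square roots.

The main idea is the following. Call a line \emph{separating} if $s$ and $t$ lie strictly on opposite sides of it. The other lines confine the path to a convex polygon $K$, and it is easy to list the $O(n)$ possible turns on the boundary of $K$. The difficulty lies in the $\Theta(n^2)$ crossings between separating lines. We map each separating line to a point in $\mathbb{R}^3$, consisting of its unit normal and its offset. We then prove that \emph{a shortest path can turn from one separating line to another only if their two points lie on a common supporting plane of the convex hull of all these points}. After ties are broken, this leaves $O(n)$ candidate turns, and Dijkstra's algorithm finishes the job.

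The same analysis shows that only the lines bounding $K$ and two other convex polygons are needed. This improves the time to $O(n\log h)$, where $h$ is the total number of edges of the three polygons. In particular, if the lines are given as $k$ pencils or parallel families, the time is $O(n+k\log k)$, which covers the special cases of~\cite{EH99,Hart,KV} and improves the bound of~\cite{EH99}.

Two of our ingredients are classical. The map to $\mathbb{R}^3$ is Blaschke's cylinder model of Laguerre geometry~\cite{Blaschke}. The link between circles tangent to four lines and equalities among the side lengths of a quadrilateral goes back to Pitot and Steiner; see~\cite{AB} for a modern treatment. Our contribution is to show that these notions govern globally shortest paths in an arbitrary arrangement.

\paragraph{Outline.}
Section~\ref{sec:pre} introduces notation and basic facts. Section~\ref{sec:algo} presents the algorithm and proves the structural results behind it. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:con} mentions some open problems.

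\section{Preliminaries}
\label{sec:pre}

We write $\overline{xy}$ for the segment joining $x$ and $y$, $\len{xy}$ for its length, and $d(s,t)$ for the length of a shortest \st\ path in $\calA$. We assume that no line of $\calL$ contains both $s$ and $t$, and that the lines are not all parallel. Both exceptions are trivial and can be detected in $O(n)$ time. Then $\calA$ is connected and a shortest path exists.

A shortest \st\ path $\Pi$ is a simple polygonal path. Its maximal segments are its \emph{links}, and a common endpoint of two consecutive links is a \emph{turn}. We say that $\Pi$ \emph{uses} a line if one of its links lies on that line. For $x,y\in\Pi$, let $\Pi[x,y]$ be the subpath between them and $|\Pi[x,y]|$ its length.

Let $\calS\subseteq\calL$ be the set of separating lines. Each of them has an \emph{$s$-side} and a \emph{$t$-side}, which we take to be closed half-planes. Each line of $\calL\setminus\calS$ bounds exactly one closed half-plane that contains both $s$ and $t$. Note that the lines through $s$ or $t$ belong to $\calL\setminus\calS$. We define three convex polygons, possibly unbounded:
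\begin{itemize}
\item $K$ is the intersection of these half-planes over all lines of $\calL\setminus\calS$;
\item $F_s$ is the intersection of the $s$-sides of all lines of $\calS$;
\item $F_t$ is the intersection of the $t$-sides of all lines of $\calS$.
\end{itemize}
Their interiors contain the midpoint of $\overline{st}$, the point $s$, and the point $t$, respectively. Let $h$ be their total number of edges.

The following facts are well known in this setting (cf.~\cite{BEKMS,EH99}).

\begin{observation}\label{obs:basic}
Let $\Pi$ be a shortest \st\ path and let $\lambda\in\calL$.
\begin{enumerate}
\item If $x,y\in\Pi\cap\lambda$, then $\Pi[x,y]=\overline{xy}$.
\item If $\lambda\in\calS$ and $x\in\Pi\cap\lambda$, then $\Pi[s,x]$ lies in the $s$-side of $\lambda$ and $\Pi[x,t]$ lies in its $t$-side.
\item $\Pi\subseteq K$, and every link on a line of $\calL\setminus\calS$ lies in an edge of $K$.
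\end{enumerate}
\end{observation}
\begin{proof}
The segment $\overline{xy}$ lies in $\calA$ and is the unique shortest curve from $x$ to $y$. This proves (1). Hence $\Pi$ never returns to a line after leaving it, which gives (2) and $\Pi\subseteq K$. A line of $\calL\setminus\calS$ misses the interior of $K$, so a segment that it shares with $K$ lies in an edge.
\end{proof}

\paragraph{The lifting.}
For $\lambda\in\calS$, let $\nu_\lambda$ be the unit normal of $\lambda$ that points into its $t$-side, and write $\lambda=\{x:\ip{\nu_\lambda}{x}=p_\lambda\}$. The \emph{lifted point} of $\lambda$ is
\[
\lambda^*=(\nu_\lambda,p_\lambda)\in\mathbb{R}^3 .
\]
Let $\calS^*$ be the set of lifted points. Moving the origin of the plane to $v$ replaces $(\nu,p)$ by $(\nu,p-\ip{\nu}{v})$. This is an invertible linear map of $\mathbb{R}^3$, and so are the maps induced by rotations and reflections. The supporting planes of $\calS^*$ can therefore be studied in any Cartesian coordinate system.

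\section{Our algorithm}
\label{sec:algo}

Section~\ref{sec:overview} states the key lemma. Section~\ref{sec:graph} derives an $O(n\log n)$ time algorithm from it, and Section~\ref{sec:key} proves it. Section~\ref{sec:prune} improves the time to $O(n\log h)$.

\subsection{Overview}
\label{sec:overview}

The algorithm has two steps. The \emph{pruning step} discards every line that contains no edge of $K$, $F_s$, or $F_t$. The \emph{graph step} builds a graph of linear size on the remaining lines and runs Dijkstra's algorithm on it. The graph step works for any set of lines, so we describe it first. It relies on the following lemma, which holds in every arrangement, degenerate or not.

\begin{lemma}\label{lem:key}
Suppose a shortest \st\ path has consecutive links on two separating lines $\ell$ and $m$. Then some plane through $\ell^*$ and $m^*$ has all of $\calS^*$ on one closed side.
\end{lemma}

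The plane has a geometric meaning. Consider the disks that are tangent to $\ell$ and $m$ and lie either in both $s$-sides or in both $t$-sides. Apart from a limiting case of infinite radius, the lemma says that one of these disks is contained in $F_s$ or in $F_t$. Thus the pairs of lines at which a shortest path can turn behave like the edges of a Delaunay triangulation.

\subsection{The graph step}
\label{sec:graph}

We first compute a set $E$ of $O(n)$ pairs of separating lines. If $|\calS|\le3$, let $E$ contain all pairs. Assume now that $|\calS|\ge4$.

Suppose first that no four points of $\calS^*$ are coplanar. Then their convex hull is a simplicial polytope, and any two points of $\calS^*$ on a supporting plane span one of its edges. Let $E$ be the set of pairs of lines that correspond to hull edges. It has at most $3|\calS|-6$ elements and can be computed in $O(n\log n)$ time and $O(n)$ space~\cite{PH}.

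In general, we compute the hull under a symbolic perturbation~\cite{EM} of the separating lines. Choose coordinates in which $t-s$ points along the positive $x$-axis. Then $\nu_\lambda=(1-u_\lambda^2,\,2u_\lambda)/(1+u_\lambda^2)$ for some $u_\lambda\in(-1,1)$. List all the numbers $u_\lambda$ and $p_\lambda$ as $z_1,z_2,\ldots$, and replace $z_i$ by $z_i+\varepsilon^{M^i}$, where $M$ is a large integer constant.

After positive denominators are cleared, each test of the hull algorithm asks for the sign of a polynomial of degree less than $M$ in $O(1)$ of the $z_i$. Distinct monomials in the perturbations are distinct powers of $\varepsilon$, and their order can be read from the indices. So the sign for small $\varepsilon>0$ is found in $O(1)$ time, and it is nonzero unless the polynomial is identically zero. In particular, no four perturbed lifted points are coplanar. Within the same bounds as before, we obtain a set $E$ that describes the edges of the perturbed hull for all sufficiently small $\varepsilon>0$. The rest of the algorithm uses the original lines.

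\paragraph{The graph $G$.}
A \emph{junction} is a pair of non-parallel lines of one of the following types:
\begin{enumerate}
\item the lines of two consecutive edges of $K$;
\item a separating line and the line of a closed edge of $K$ that it meets;
\item a pair in $E$.
\end{enumerate}
A separating line passes through the interior of $K$, so it meets at most four edges. Hence there are $O(n)$ junctions. We compute $K$ in $O(n\log n)$ time, and we find the edges met by each separating line by binary search.

The graph $G$ has a node for each junction. This node is located at the intersection of the two lines and is \emph{attached} to both. There is also a node for $s$, attached to the lines of the at most two edges of $K$ that contain $s$, and a similar node for $t$. On each line we sort the attached nodes, and we join consecutive ones by an edge whose weight is their Euclidean distance (possibly zero). The graph has size $O(n)$ and is built in $O(n\log n)$ time.

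\begin{lemma}\label{lem:graph}
The distance from $s$ to $t$ in $G$ is $d(s,t)$.
\end{lemma}
\begin{proof}
Every path in $G$ traces a walk in $\calA$ of the same length. It remains to find an \st\ walk in $G$ of length at most $d(s,t)$.

For small $\varepsilon>0$, let $\Pi_\varepsilon$ be a shortest \st\ path in the perturbed arrangement. (If $|\calS|\le3$, no line is perturbed.) The perturbed lines still separate $s$ and $t$, and the other lines have not moved. Thus $K$ is unchanged, and $s$ and $t$ still lie on lines.

Take a shortest path in the original arrangement. Its consecutive lines are not parallel, so their intersection points depend continuously on $\varepsilon$. Following the same sequence of lines in the perturbed arrangement shows that
\[
\limsup_{\varepsilon\to0}|\Pi_\varepsilon|\le d(s,t).
\]

Each $\Pi_\varepsilon$ uses a line in at most one link, and these paths stay in a bounded region. We can therefore choose a sequence $\varepsilon\to0$ along which $\Pi_\varepsilon$ always uses the same lines $\lambda_1,\ldots,\lambda_r$ in this order, and its $i$-th turn converges to a point $x_i$. The original lines $\lambda_i$ and $\lambda_{i+1}$ are distinct and both contain $x_i$, so they are not parallel. We claim that they form a junction.
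\begin{itemize}
\item If both are separating, then their pair is in $E$, by Lemma~\ref{lem:key} applied to $\Pi_\varepsilon$.
\item If exactly one is separating, then by Observation~\ref{obs:basic}(3) the turn of $\Pi_\varepsilon$ lies on the edge of $K$ carried by the other line. So does its limit $x_i$.
\item If neither is separating, then they carry two edges of $K$ that share a point.
\end{itemize}
By Observation~\ref{obs:basic}(3) again, $s$ is attached to $\lambda_1$ and $t$ is attached to $\lambda_r$. Any two nodes attached to the same line are joined in $G$ by a path whose length is their Euclidean distance. So $G$ has a walk through $s,x_1,\ldots,x_{r-1},t$ of length $\lim|\Pi_\varepsilon|\le d(s,t)$.
\end{proof}

Dijkstra's algorithm on $G$ now finds a shortest path in $O(n\log n)$ time and $O(n)$ space.

\subsection{Proof of Lemma~\ref{lem:key}}
\label{sec:key}

We assign a number $\kappa(\lambda)$ to each line that the path meets before or after a given turn. We first show that the path runs straight from the turn to a later line with the largest number, and that it comes straight from an earlier line with the smallest number. We then show that these two lines give a shortcut unless their numbers are in the right order. That order is exactly what a supporting plane requires.

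\paragraph{The frame of a turn.}
Let $\Pi$ be a shortest \st\ path, and let $v$ be a turn whose incoming link lies on $\ell$ and whose outgoing link lies on $m$. For now \emph{we assume only that $m$ is separating}, because Section~\ref{sec:prune} needs this generality.

Put the origin at $v$. After a rotation and possibly a reflection, the incoming and outgoing links have directions
\[
e_1=(1,0),\qquad e_2=(\cos\omega,\sin\omega),\qquad 0<\omega<\pi .
\]
We call $\omega$ the \emph{turning angle}. Let $Q=\{\alpha e_1+\beta e_2:\alpha,\beta\ge0\}$. After $v$, the path does not return to $\ell$, so it stays in $\{\beta\ge0\}$. The incoming link lies in $\{\alpha\le0\}$, which is therefore the $s$-side of $m$. By Observation~\ref{obs:basic}(2),
\[
\Pi[v,t]\subseteq Q .
\]
Set $\nu_\ell=(0,1)$ and $\nu_m=(\sin\omega,-\cos\omega)$. For separating lines this agrees with Section~\ref{sec:pre}. Define
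\[
c=(\cot\tfrac{\omega}{2},\,1),\qquad\text{so that}\qquad \ip{\nu_\ell}{c}=\ip{\nu_m}{c}=1 .
\]
Thus $c$ is the center of the unit disk inscribed in $Q$.

\begin{observation}\label{obs:through}
Every separating line $\lambda$ through $v$ satisfies $\ip{\nu_\lambda}{c}\ge1$.
\end{observation}
\begin{proof}
By Observation~\ref{obs:basic}(2), $\ip{\nu_\lambda}{e_1}\ge0$ and $\ip{\nu_\lambda}{e_2}\ge0$. Hence $\nu_\lambda=x\nu_\ell+y\nu_m$ with $x,y\ge0$, and $\ip{\nu_\lambda}{c}=x+y\ge|\nu_\lambda|=1$.
\end{proof}

Consider a line $\lambda\in\calL$, separating or not, that meets $\Pi$ but does not contain $v$. Call it \emph{early} if it meets $\Pi[s,v]$ and \emph{late} if it meets $\Pi[v,t]$. By Observation~\ref{obs:basic}(1), it cannot be both. Write $\lambda=\{x:\ip{\nu_\lambda}{x}=p_\lambda\}$, choosing the unit normal so that $p_\lambda<0$ if $\lambda$ is early and $p_\lambda>0$ if $\lambda$ is late. For separating lines this again agrees with Section~\ref{sec:pre}. Define
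\[
\kappa(\lambda)=\frac{1-\ip{\nu_\lambda}{c}}{p_\lambda}.
\]
For a real number $\kappa$, consider the inequality
\begin{equation}\label{eq:support}
\ip{\nu_\lambda}{c}+\kappa\,p_\lambda\ \ge\ 1 .
\end{equation}
A late line satisfies it if and only if $\kappa(\lambda)\le\kappa$. An early line satisfies it if and only if $\kappa(\lambda)\ge\kappa$. Separating lines through $v$ satisfy it for every $\kappa$, by Observation~\ref{obs:through}. The lines $\ell$ and $m$ satisfy it with equality.

By Observation~\ref{obs:basic}(1), every link after the outgoing link lies on a late line. Such a link exists because $t\notin m$. Let $\kappa^+$ be the maximum of $\kappa(\lambda)$ over all late lines.

\begin{lemma}\label{lem:straight}
Some late line $\rho$ with $\kappa(\rho)=\kappa^+$ meets the outgoing link.
\end{lemma}
\begin{proof}
Let $w$ be the first point of $\Pi[v,t]$ that lies on a late line $\rho$ with $\kappa(\rho)=\kappa^+$. Note that $w\in Q$. We will define a real function $\tau$ with the following two properties.
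\begin{enumerate}
\item[(a)] If $x\ne y$ both lie on $m$, or both lie on a late line $\lambda$, then $|\tau(x)-\tau(y)|\le\len{xy}$. The inequality is strict on a late line with $\kappa(\lambda)<\kappa^+$.
\item[(b)] There is a path from $v$ to $w$ in $\ell\cup m\cup\rho$ of length $|\tau(w)-\tau(v)|$.
\end{enumerate}
These imply the lemma. Indeed, if $w$ were not on the outgoing link, then $\Pi[v,w]$ would contain a segment of positive length on a late line $\lambda$. By the choice of $w$, we would have $\kappa(\lambda)<\kappa^+$. Summing (a) over the segments of $\Pi[v,w]$ would give $|\Pi[v,w]|>|\tau(w)-\tau(v)|$, and (b) would provide a shortcut.

\medskip
Suppose first that $\kappa^+\ne0$. Let $D$ be the disk with center $o=-c/\kappa^+$ and radius $R=1/|\kappa^+|$. It is tangent to $\ell$ and $m$. For a late line $\lambda$,
\begin{equation}\label{eq:dist}
p_\lambda-\ip{\nu_\lambda}{o}=\frac{\ip{\nu_\lambda}{c}+\kappa^+p_\lambda}{\kappa^+}.
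\end{equation}
The numerator is at least $1$, with equality exactly when $\kappa(\lambda)=\kappa^+$. So no late line meets the interior of $D$, and the late lines tangent to $D$ are those with $\kappa(\lambda)=\kappa^+$. Let $T$ be the point where $\rho$ touches $D$.

For $x$ outside the interior of $D$, let $\tau(x)=\sqrt{|x-o|^2-R^2}$ be the length of a tangent from $x$ to $D$. On a line at distance $R'\ge R$ from $o$, we have $\tau=\sqrt{\xi^2+R'^2-R^2}$, where $\xi$ is the signed distance along the line from the point nearest to $o$. This proves (a). For (b) there are two cases.

\paragraph{The case $\kappa^+>0$.}
Here $D\subseteq-Q$. Since $T\in-Q$ and $T\ne v$, we have $T\notin Q$. So $\overline{Tw}$ enters $Q$ at a point $u$ on one of its two bounding rays. The line of that ray touches $D$ on the opposite side of $v$, so $\tau(u)=\tau(v)+\len{vu}$. As $u$ lies between $T$ and $w$, we also have $\tau(w)=\tau(u)+\len{uw}$. The path $v,u,w$ satisfies (b).

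\paragraph{The case $\kappa^+<0$.}
Here $D\subseteq Q$, and $D$ touches the two bounding rays of $Q$ at points $T_1$ and $T_2$. By~\eqref{eq:dist}, $D$ lies in the closed side of $\rho$ that does not contain $v$. So $\rho$ meets $\overline{vT_1}$ and $\overline{vT_2}$, say at $u_1$ and $u_2$, and $\rho\cap Q=\overline{u_1u_2}$. This segment contains both $T$ and $w$, so $w$ lies between $T$ and $u_i$ for some $i$. Then $\tau(v)=\len{vu_i}+\tau(u_i)$ and $\tau(u_i)=\len{u_iw}+\tau(w)$. The path $v,u_i,w$ satisfies (b).

\paragraph{The case $\kappa^+=0$.}
In this remaining case, let $\tau(x)=\ip{x}{c}\tan\frac\omega2$, that is, $\tau(\alpha e_1+\beta e_2)=\alpha+\beta$. Let $\lambda$ be $m$ or a late line, and let $f$ be a unit vector along it. Then $\ip{\nu_\lambda}{c}\ge1$, and hence
\[
\ip{f}{c}^2=|c|^2-\ip{\nu_\lambda}{c}^2\le|c|^2-1=\cot^2\tfrac\omega2 .
\]
The inequality is strict if $\kappa(\lambda)<0$. This proves (a).

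The only unit vectors $\nu$ with $\ip{\nu}{c}=1$ are $\nu_\ell$ and $\nu_m$, so $\rho$ is parallel to $\ell$ or to $m$. Write $w=\alpha e_1+\beta e_2$ with $\alpha,\beta\ge0$. The path $v,\beta e_2,w$ in the former case, and the path $v,\alpha e_1,w$ in the latter, satisfies (b).
\end{proof}

We next compute $\kappa$ for two kinds of lines. Let $A,B>0$. A late line $\rho$ through $Be_2$ has direction angle $\omega-\gamma$ for a unique $\gamma\in(0,\pi)$. Then $\nu_\rho=(-\sin(\omega-\gamma),\cos(\omega-\gamma))$, $p_\rho=B\sin\gamma$, and $\ip{\nu_\rho}{c}=\cot\frac\omega2\sin\gamma-\cos\gamma$. An early line $\sigma$ through $-Ae_1$ has direction angle $\delta$ for a unique $\delta\in(0,\pi)$. Then $\nu_\sigma=(\sin\delta,-\cos\delta)$, $p_\sigma=-A\sin\delta$, and $\ip{\nu_\sigma}{c}=\cot\frac\omega2\sin\delta-\cos\delta$. Therefore
\begin{equation}\label{eq:kappa}
\kappa(\rho)=\frac{\cot\frac\gamma2-\cot\frac\omega2}{B},\qquad
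\kappa(\sigma)=\frac{\cot\frac\omega2-\cot\frac\delta2}{A}.
\end{equation}

\begin{lemma}\label{lem:flip}
Let $a=-Ae_1$ and $b=Be_2$ with $A,B>0$. Let $\sigma$ be an early line through $a$ that misses $\overline{vb}$, and let $\rho$ be a late line through $b$ that misses $\overline{av}$. If $\kappa(\sigma)<\kappa(\rho)$, then $\sigma$ and $\rho$ cross at a point $z$ with $\len{az}+\len{zb}<A+B$.
\end{lemma}
\begin{proof}
Define $\gamma$ and $\delta$ as above, and let $\psi\in(0,\omega)$ be the direction angle of $b-a$. Since $\sigma$ misses $\overline{vb}$ and $\rho$ misses $\overline{av}$, we have $\omega-\gamma<\psi<\delta$. By~\eqref{eq:kappa}, the quantity
\[
\Lambda:=AB\,\bigl(\kappa(\rho)-\kappa(\sigma)\bigr)
=A\bigl(\cot\tfrac\gamma2-\cot\tfrac\omega2\bigr)+B\bigl(\cot\tfrac\delta2-\cot\tfrac\omega2\bigr)
\]
is positive. Hence $\gamma<\omega$ or $\delta<\omega$, and in either case $\gamma+\delta-\omega<\pi$.

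Set $\eta=(\delta+\gamma-\omega)/2\in(0,\pi/2)$ and $\mu=(\delta+\omega-\gamma)/2$. Let $f_\sigma$ and $f_\rho$ be the unit vectors with direction angles $\mu+\eta=\delta$ and $\mu-\eta=\omega-\gamma$. The vector $b-a$ lies strictly between them, so $b-a=Xf_\sigma+Yf_\rho$ with $X,Y>0$. The point $z=a+Xf_\sigma$ lies on both lines, and $\len{az}+\len{zb}=X+Y$.

Projecting $b-a=Ae_1+Be_2$ onto the direction $\mu$ gives $(X+Y)\cos\eta=A\cos\mu+B\cos(\omega-\mu)$. Consequently,
\begin{align*}
(A+B-X-Y)\cos\eta
&=A(\cos\eta-\cos\mu)+B\bigl(\cos\eta-\cos(\omega-\mu)\bigr)\\
&=2A\sin\tfrac\delta2\,\sin\tfrac{\omega-\gamma}2+2B\sin\tfrac\gamma2\,\sin\tfrac{\omega-\delta}2\\
&=2\Lambda\,\sin\tfrac\omega2\,\sin\tfrac\gamma2\,\sin\tfrac\delta2\ >\ 0 .
\end{align*}
Since $\cos\eta>0$, the lemma follows.
\end{proof}

\paragraph{Proving Lemma~\ref{lem:key}.}
Now let both $\ell$ and $m$ be separating. By Lemma~\ref{lem:straight}, a late line $\rho$ with $\kappa(\rho)=\kappa^+$ passes through a point $b\ne v$ of the outgoing link.

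Since $\ell$ is separating, Lemma~\ref{lem:straight} also applies to the reversed path at $v$. Reversal exchanges early and late lines. It negates $c$, every $\nu_\lambda$, and every $p_\lambda$, and hence it negates every $\kappa(\lambda)$. We obtain an early line $\sigma$ that minimizes $\kappa$ among all early lines and passes through a point $a\ne v$ of the incoming link.

The line $\sigma$ is not late, so it misses $\overline{vb}$. The line $\rho$ is not early, so it misses $\overline{av}$. If $\kappa(\sigma)<\kappa^+$, then Lemma~\ref{lem:flip} gives a path from $a$ to $b$ in $\sigma\cup\rho$ that is shorter than $\Pi[a,b]$. This is impossible, so every early line has $\kappa(\lambda)\ge\kappa^+$.

Every separating line meets $\Pi$, so it is early, is late, or contains $v$. We conclude that
\begin{equation}\label{eq:all}
\ip{\nu_\lambda}{c}+\kappa^+p_\lambda\ge1\qquad\text{for all }\lambda\in\calS,
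\end{equation}
with equality for $\ell$ and $m$. As $c\ne0$, the set $\{(\nu,p):\ip{\nu}{c}+\kappa^+p=1\}$ is a plane, and it has the required properties. This proves Lemma~\ref{lem:key}.

\subsection{The pruning step}
\label{sec:prune}

Call a line \emph{essential} if it contains an edge of $K$, $F_s$, or $F_t$. We show that all other lines can be discarded. Rules for discarding lines also appear in~\cite{EH99,Likhtarov}. We keep the notation of Section~\ref{sec:key}.

\begin{lemma}\label{lem:positive}
Let $v$ be a turn of a shortest path $\Pi$ whose outgoing link lies on a separating line $m$. If $\kappa^+>0$, then $m$ contains an edge of $F_s$.
\end{lemma}
\begin{proof}
It suffices to prove~\eqref{eq:all}. Indeed, the identity~\eqref{eq:dist} then shows that the disk $D$ from the proof of Lemma~\ref{lem:straight} lies in $F_s$. Since $D$ is tangent to $m$ and $F_s$ lies in the $s$-side of $m$, the point of tangency lies on an edge of $F_s$. The line of this edge is tangent to $D$ at that point, so it is $m$.

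We have already proved~\eqref{eq:all} when $\ell$ is separating, so assume that it is not. We only need to show that $\kappa(\sigma)\ge\kappa^+$ for each early separating line $\sigma$.

Let $\rho$ be given by Lemma~\ref{lem:straight}, and let $b$ be its point on the outgoing link. The line $\rho$ touches $D\subseteq-Q$, so it crosses $\ell$ at a point $q$ that is a negative multiple of $e_1$. Let $\Delta$ be the triangle with vertices $q,v,b$. The subpath $\Pi[s,v]$ lies in the side of $\ell$ that contains $K$, in the $s$-side of $m$, and in the side of $\rho$ that contains $v$. Hence $\Pi[s,v]\subseteq\Delta$.

The line $\sigma$ has $v$ and $b$ strictly on its $t$-side, and it has $s\in\Delta$ strictly on its $s$-side. So $q$ is strictly on its $s$-side. Thus $\sigma\cap\Delta=\overline{az}$, where $a$ is interior to $\overline{qv}$ and $z$ is interior to $\overline{qb}$. In particular, $\sigma$ misses $\overline{vb}$ and $\rho$ misses $\overline{av}$. Let $w\in\overline{az}$ be a point of $\Pi[s,v]$ on $\sigma$. If $\kappa(\sigma)<\kappa^+$, then Lemma~\ref{lem:flip} and the triangle inequality give
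\[
\len{wz}+\len{zb}
=\len{az}+\len{zb}-\len{aw}
<\len{av}+\len{vb}-\len{aw}
\le\len{wv}+\len{vb}
\le|\Pi[w,b]| .
\]
The path $w,z,b$ lies in $\sigma\cup\rho$, so it is a shortcut, a contradiction.
\end{proof}

\begin{lemma}\label{lem:essential}
Some shortest \st\ path uses only essential lines.
\end{lemma}
\begin{proof}
Choose a shortest path $\Pi$ that uses as few non-essential lines as possible. Suppose it has a link $\overline{vv'}$, directed from $v$ to $v'$, on a non-essential line $m$. By Observation~\ref{obs:basic}(3), $m$ is separating. So $v$ and $v'$ are turns, and they are in opposite directions. Let $\omega$ and $\omega'$ be their turning angles.

Let $\kappa_1$ be the value of $\kappa^+$ for $\Pi$ at $v$, and let $\kappa_2$ be its value for the reversed path at $v'$. By Lemma~\ref{lem:positive}, $\kappa_1\le0$. The same lemma with $s$ and $t$ exchanged gives $\kappa_2\le0$. On the other hand, applying~\eqref{eq:kappa} to the lines of the two neighboring links gives
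\[
\kappa_1\ge\frac{\cot\frac{\omega'}2-\cot\frac\omega2}{\len{vv'}},\qquad
\kappa_2\ge\frac{\cot\frac{\omega}2-\cot\frac{\omega'}2}{\len{vv'}}.
\]
Hence $\omega=\omega'$ and $\kappa_1=\kappa_2=0$.

We work in the frame of $v$. Since $\omega=\omega'$, the vector that plays the role of $c$ for the reversed path at $v'$ is $-c$. Every separating line other than $m$ is late at $v$, or is late for the reversed path at $v'$. As $\kappa_1=\kappa_2=0$, it follows that $\ip{\nu_\lambda}{c}\ge1$ for all $\lambda\in\calS$. So all these normals lie on the shorter arc between $\nu_\ell$ and $\nu_m$. In particular, $\ip{\nu_\lambda}{e_2}>0$ for every separating line $\lambda$ not parallel to $m$.

Let $m'$ be the separating line that is nearest to $t$ among those parallel or equal to $m$. Points of $m'$ far enough in the direction $e_2$ lie in the $t$-sides of all separating lines. Thus $m'$ contains an edge of $F_t$, and so $m'\ne m$.

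The path meets $m'$ at a point $w=\alpha e_1+\beta e_2\in Q$ after $v'$. Property (a) in the case $\kappa^+=0$ of Lemma~\ref{lem:straight} gives $|\Pi[v,w]|\ge\alpha+\beta$. Replace $\Pi[v,w]$ by the path $v,\alpha e_1,w$, which lies in $\ell\cup m'$ and has length $\alpha+\beta$. The result is a shortest path that does not use $m$, and the only new line it can use is the essential line $m'$. This contradicts the choice of $\Pi$.
\end{proof}

We know an interior point of each of $K$, $F_s$, and $F_t$. By polarity about that point, each polygon can be obtained from a planar convex hull. The output-sensitive algorithm of Kirkpatrick and Seidel~\cite{KS} therefore finds all essential lines in $O(n\log h)$ time and $O(n)$ space. By Lemma~\ref{lem:essential}, it suffices to run the graph step on these at most $h$ lines, which takes $O(h\log h)$ time. We have proved our main result.

\begin{theorem}\label{thm:main}
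Given $n$ lines in the plane and two points $s$ and $t$ on them, a Euclidean shortest \st\ path in the union of the lines can be computed deterministically in $O(n\log n)$ time and $O(n)$ space. More precisely, the time is $O(n\log h)$, where $h$ is the total number of edges of $K$, $F_s$, and $F_t$.
\end{theorem}

Suppose that the input is given as $k$ families, each consisting of concurrent lines or of parallel lines. A convex polygon has at most two edges on the lines of one family. For each of the three polygons, we can thus reduce each family separately to at most two half-planes in linear time. At most $6k$ lines remain, and the total time is $O(n+k\log k)$.

\section{The lower bound}
\label{sec:lower}

A shortest path may have to list the edges of a convex polygon in order, so reporting it is as hard as sorting. The following theorem shows that its length alone is also hard to obtain.

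\begin{theorem}
In the algebraic computation tree model, deciding whether $d(s,t)$ is at most a given number requires $\Omega(n\log n)$ time.
\end{theorem}
\begin{proof}
Given distinct positive numbers $u_1,\ldots,u_n$, take the lines $(1-u_i^2)x+2u_iy=1+u_i^2$ together with $x=1$ and $x=-1$. Let $s=(1,0)$ and $t=(-1,0)$. The $i$-th line is tangent to the unit circle at the angle $2\arctan u_i\in(0,\pi)$.

No line is separating, and $K$ contains the half-strip $\{|x|\le1,\ y\le0\}$. By Observation~\ref{obs:basic}(3), the shortest path follows the upper boundary of $K$. Let $g_0,\ldots,g_n$ be the angles between consecutive points of tangency, including $s$ and $t$. They sum to $\pi$, so by strict convexity
\[
d(s,t)=\sum_{j=0}^n2\tan\frac{g_j}2\ \ge\ 2(n+1)\tan\frac{\pi}{2n+2},
\]
with equality exactly when all $g_j$ are equal.

Take the right-hand side as the threshold. Among vectors with distinct positive coordinates, which form an open set, the accepted inputs are the $n!$ permutations of a single vector. Each is an isolated point of the accepted set. By Ben-Or's theorem~\cite{BenOr}, a tree that decides membership in a subset of $\mathbb{R}^n$ with $C$ connected components has depth $\Omega(\log C-n)$. With $C\ge n!$, this is $\Omega(n\log n)$.
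\end{proof}

\section{Concluding remarks}
\label{sec:con}

We have shown that a shortest path in an arrangement of $n$ lines can be found in $O(n\log n)$ time and $O(n)$ space. These are the same bounds as for explicit obstacles with $n$ vertices~\cite{Wang21}, although the obstacles here can have quadratically many vertices.

Unlike the algorithms of~\cite{HS,Wang21}, ours does not produce a shortest path map, since the set of separating lines depends on the target. It would be interesting to know what query time is possible for a fixed source with near-linear space.

A second question concerns arrangements of $n$ line segments. Eppstein and Hart~\cite{EH97} gave an $O(n^{3/2})$ time algorithm for horizontal and vertical segments. Our proof does not extend directly to arbitrary segments, because the shortcuts in Lemmas~\ref{lem:straight} and~\ref{lem:flip} may run past an endpoint. We leave open whether that problem can be solved in $O(n^{2-\epsilon})$ time for some $\epsilon>0$.

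\footnotesize
\begin{thebibliography}{99}

\bibitem{AB}
A.~V. Akopyan and A.~I. Bobenko.
Incircular nets and confocal conics.
\emph{Transactions of the American Mathematical Society}, 370:2825--2854, 2018.

\bibitem{BenOr}
M.~Ben-Or.
Lower bounds for algebraic computation trees.
In \emph{Proc. 15th ACM Symposium on Theory of Computing}, pages 80--86, 1983.

\bibitem{Blaschke}
W.~Blaschke.
\emph{Vorlesungen \"uber Differentialgeometrie III: Differentialgeometrie der Kreise und Kugeln}.
Springer, 1929.

\bibitem{BEKMS}
P.~Bose, W.~Evans, D.~Kirkpatrick, M.~McAllister, and J.~Snoeyink.
Approximating shortest paths in arrangements of lines.
In \emph{Proc. 8th Canadian Conference on Computational Geometry}, pages 143--148, 1996.

\bibitem{EM}
H.~Edelsbrunner and E.~P. M\"ucke.
Simulation of simplicity: A technique to cope with degenerate cases in geometric algorithms.
\emph{ACM Transactions on Graphics}, 9:66--104, 1990.

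\bibitem{EOS}
H.~Edelsbrunner, J.~O'Rourke, and R.~Seidel.
Constructing arrangements of lines and hyperplanes with applications.
\emph{SIAM Journal on Computing}, 15:341--363, 1986.

\bibitem{EH97}
D.~Eppstein and D.~Hart.
An efficient algorithm for shortest paths in vertical and horizontal segments.
In \emph{Proc. 5th Workshop on Algorithms and Data Structures}, pages 234--247, 1997.

\bibitem{EH99}
D.~Eppstein and D.~Hart.
Shortest paths in an arrangement with $k$ line orientations.
In \emph{Proc. 10th ACM-SIAM Symposium on Discrete Algorithms}, pages 310--316, 1999.

\bibitem{Hart}
D.~Hart.
Shortest paths in two intersecting pencils of lines.
In \emph{Proc. 15th Canadian Conference on Computational Geometry}, 2003.

\bibitem{HKRS}
M.~R. Henzinger, P.~Klein, S.~Rao, and S.~Subramanian.
Faster shortest-path algorithms for planar graphs.
\emph{Journal of Computer and System Sciences}, 55:3--23, 1997.

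\bibitem{HS}
J.~Hershberger and S.~Suri.
An optimal algorithm for Euclidean shortest paths in the plane.
\emph{SIAM Journal on Computing}, 28:2215--2256, 1999.

\bibitem{KV}
T.~Kavitha and K.~Varadarajan.
On shortest paths in line arrangements.
In \emph{Proc. 15th Canadian Conference on Computational Geometry}, 2003.

\bibitem{KS}
D.~G. Kirkpatrick and R.~Seidel.
The ultimate planar convex hull algorithm?
\emph{SIAM Journal on Computing}, 15:287--299, 1986.

\bibitem{Likhtarov}
A.~Likhtarov.
\emph{Shortest paths in line arrangements}.
Master's thesis, University of British Columbia, 2020.

\bibitem{Mitchell}
J.~S.~B. Mitchell.
Geometric shortest paths and network optimization.
In \emph{Handbook of Computational Geometry}, pages 633--701. Elsevier, 2000.

\bibitem{PH}
F.~P. Preparata and S.~J. Hong.
Convex hulls of finite sets of points in two and three dimensions.
\emph{Communications of the ACM}, 20:87--93, 1977.

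\bibitem{Wang21}
H.~Wang.
Shortest paths among obstacles in the plane revisited.
In \emph{Proc. 32nd ACM-SIAM Symposium on Discrete Algorithms}, pages 810--821, 2021.

\bibitem{Wang23}
H.~Wang.
A new algorithm for Euclidean shortest paths in the plane.
\emph{Journal of the ACM}, 70(2), 2023.

\end{thebibliography}

\end{document}
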